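\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Green}{\mathrm{G}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\LE}{\mathcal{E}}
\newcommand{\LG}{\mathcal{G}}
\newcommand{\LZ}{\mathcal{Z}}
\newcommand{\blm}{\mathfrak{m}^{\mathrm{loop}}}
\newcommand{\bub}{\mathfrak{m}^{\mathrm{bub}}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\epsilon}
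\newcommand{\bs}{\boldsymbol}
\newcommand{\cut}{\mathsf{c}}
\newcommand{\pk}{\mathsf{p}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Gaussian free field with branch points\\ and spin correlations of the Ashkin--Teller model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
We compute all multipoint correlations of the two spins of the continuum critical Ashkin--Teller model in simply connected domains. The result holds on the whole critical line apart from its Potts endpoint. The $n$-point function is a Riemann theta series of a hyperelliptic curve of genus $n-1$, as predicted by the conformal field theory of Al.~B.~Zamolodchikov. For a generic coupling constant, only the cases $n\le 2$ had been proved. The proof uses a martingale for level lines of the Gaussian free field in which logarithmic singularities are replaced by branch points. The counterpart of the reduced Green's energy is a mass of Brownian loops, which we evaluate exactly. Sending the boundary to infinity gives the whole-plane formula for every even number of spins.
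\end{abstract}

\tableofcontents

\section{Introduction}
The Ashkin--Teller (AT) model consists of two Ising models coupled by a four-spin interaction. It has a line of critical points along which the exponents vary continuously. This line passes through a pair of independent Ising models and ends at the four-state Potts model. Conformal field theory describes it by a Gaussian free field (GFF) in which each spin is a branch point. On this basis Al.~B.~Zamolodchikov predicted that the multipoint spin correlations are theta series of a hyperelliptic curve~\cite{Zam86,Zam87}; see also~\cite{DFMS}. On the probabilistic side, a continuum AT model was recently built from level lines of the GFF~\cite{AL,AHL}. The two-valued sets in that construction are the scaling limits of the lattice current clusters, by~\cite{DLQ} at the Ising point and by the preprint~\cite{OAI} on the whole line. In this article, we prove the predicted formula for the continuum model, for any number of spins.

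\paragraph*{Continuum Ashkin--Teller model.}
Let $\Gamma$ be a zero-boundary GFF in a simply connected domain $\Omega\subsetneq\C$. Its covariance $\Green(\Omega;z,w)$ is normalized to behave like $-\log|z-w|$, so that the field jumps by $\pi$ across a level line. For a GFF with constant boundary value in $[a,b]$, where $b-a\ge\pi$, we write $\A\{a,b\}$ for the two-valued local set with values $a$ and $b$~\cite{ASW}. It is empty if the boundary value is $a$ or $b$. Fix
\[g\in[1,4),\qquad L=\pi\sqrt g\in[\pi,2\pi).\]
The critical line of the square lattice corresponds to $g\in(4/3,4]$, with Ising at $g=2$ and Potts at $g=4$.

We define nested \emph{cells}, each with a height in $L\Z$. The first cell is $\Omega$, with height $0$. In a cell of height $kL$, sample $\A\{kL-\pi,kL+\pi\}$. This is a $\CLE_4$ gasket, and we call its complementary components the \emph{holes} of the cell. In each hole with value $kL\pm\pi$, sample the two-valued set with values $kL$ and $(k\pm1)L$. Its complementary components are the cells of the next generation.

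Give the sign $s(\Omega)=1$ to the first cell, and independent fair signs $s(O)$ to all other cells $O$. For $z\in\Omega$ and $\eps>0$, let $O$ be the first cell containing $z$ whose hole around $z$ has conformal radius at most $\eps$ seen from $z$. If $O$ has height $kL$, the two spins at scale $\eps$ are
\[\sigma_\eps(z)=s(O),\qquad \tilde\sigma_\eps(z)=(-1)^k s(O).\]
We obtain three results.
\begin{itemize}
\item Every renormalized mixed correlation of $\sigma_\eps$ and $\tilde\sigma_\eps$ converges to an explicit theta series, see Theorem~\ref{thm::main}.
\item The prefactor of this series, which does not depend on $g$, is the exponential of a renormalized mass of Brownian loops, see Theorem~\ref{thm::Brownian}.
\item As the boundary recedes, the correlations converge to the whole-plane expression of conformal field theory, see Proposition~\ref{prop::plane}.
\end{itemize}

\subsection{Spin correlations}

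\paragraph*{Hyperelliptic periods.}
For distinct points $\bs u=(u_1,\ldots,u_n)$ in $\HH$, set
\[P(z)=\prod_{j=1}^n(z-u_j)(z-\bar u_j),\qquad y(z)=\sqrt{P(z)},\qquad y>0\text{ on }\R.\]
Choose disjoint simple arcs $\cut_j$ in $\HH$ from $\R$ to $u_j$, with starting points in increasing order, and continue $y$ along them. Define the $(n-1)\times(n-1)$ matrix
\[A_{jm}=\frac2\pi\Im\int_{\cut_j}\frac{z^m\,\ud z}{y(z)},\qquad 1\le j\le n-1,\quad 0\le m\le n-2.\]
By Lemma~\ref{lem::param}, $A$ is invertible. Moreover, for each $\bs k\in\Z^n$ with $\sum_j(-1)^jk_j=0$, there is a unique real polynomial $p_{\bs k}$ of degree at most $n-2$ such that $\frac2\pi\Im\int_{\cut_j}p_{\bs k}\,\ud z/y=k_j$ for all $j$. For $I\subset\{1,\ldots,n\}$, define
\begin{align}
\LZ(\bs u)&=|\det A|^{-\frac12}\prod_{j=1}^n(2\Im u_j)^{-\frac18}\prod_{j<l}\big|(u_j-u_l)(u_j-\bar u_l)\big|^{-\frac14},\label{eqn::Z}\\
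\Theta_I(\bs u)&=\sum_{\substack{\bs k\in\Z^n\\ \sum_j(-1)^jk_j=0}}(-1)^{\sum_{j\in I}k_j}\exp\left(-\frac g\pi\int_{\HH}\frac{|p_{\bs k}(z)|^2}{|P(z)|}\,\ud^2z\right).\label{eqn::Theta}
\end{align}
For $n=1$ we read $\det A=1$ and $\Theta_I=1$. Neither function depends on the arcs. The exponent in~\eqref{eqn::Theta} is a negative definite quadratic form in $\bs k$, so $\Theta_I$ is a theta constant of genus $n-1$.

\begin{theorem}\label{thm::main}
Fix $g\in[1,4)$, distinct points $u_1,\ldots,u_n\in\Omega$ and $I\subset\{1,\ldots,n\}$. Let $\varphi$ be a conformal map from $\Omega$ onto $\HH$. Then
\begin{equation}\label{eqn::main}
\lim_{\eps\to0}\left(\frac{\pi}{4\eps^{1/8}}\right)^n\E\Bigg[\prod_{j\notin I}\sigma_\eps(u_j)\prod_{j\in I}\tilde\sigma_\eps(u_j)\Bigg]
=\prod_{j=1}^n|\varphi'(u_j)|^{\frac18}\times\LZ(\varphi(\bs u))\,\Theta_I(\varphi(\bs u)).
\end{equation}
\end{theorem}

Each term of $\LZ\Theta_I$ is one of the conformal blocks of~\cite{Zam87}, evaluated at the $2n$ points $u_j,\bar u_j$.

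The case $n=1$ follows from~\cite{SSW}. The closest earlier result is due to Aru and Lupu~\cite{AL}. They computed the two-point function of one spin, with a Euclidean cutoff, using loop soups and the gauge-twisted GFF of~\cite{Lup}. Two-point functions of $\CLE_\kappa$ in the disc were then derived in~\cite{JSW}. For more points, formulae were available at special values of $g$. The Ising correlations were found in~\cite{CHI}, and the Ising field was identified with the construction for $g=2$ in~\cite{AHL}. At $g=4$, the lattice correlations converge~\cite{ADHLM}, and those of one spin in the whole plane are given in~\cite{CX}. To our knowledge, no formula had been proved for $n\ge3$ and generic $g$.

For comparison, take $n=2$ and let $\mathsf q$ be the nome of the elliptic modulus $\tanh(\Green/2)$, where $\Green=\Green(\Omega;u_1,u_2)$. After division by the one-point functions, the RHS of~\eqref{eqn::main} is $\theta_3(\mathsf q^{g/2})/\theta_4(\mathsf q)$ for equal spins and $\theta_4(\mathsf q^{g/2})/\theta_4(\mathsf q)$ for different spins. For $g=1$ the first ratio is $\ee^{\Green/4}$, as in~\cite{AL}. For $g=2$ the ratios are $\sqrt{\cosh(\Green/2)}$ and $1$, as they should be for two independent Ising models.

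Theorem~\ref{thm::main} is proved in Section~\ref{sec::levellines}. The strategy comes from Liu, Lupu and Wu~\cite{LLW}. They show that inserting logarithmic singularities reweights the level lines by a martingale built from the reduced Green's energy. They follow this martingale through a cascade of level lines, and read off exact formulae from its expectation. We do the same with branch points; the martingale is in Lemma~\ref{lem::mart}. The use of GFF partition functions and of monodromy to build $\SLE_4$ martingales goes back to Dub\'edat~\cite{Dub09,Dub19}. Two new difficulties appear here.
\begin{itemize}
\item The mean of the branched field is multivalued, and its energy must be controlled when a level line pinches the domain. We fold it into $[0,L]$. This gives the energy a sign and shows that only trivial monodromy survives a pinch, see Lemmas~\ref{lem::fold} and~\ref{lem::terminal}.
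\item The martingale is unbounded, and the exponent $1/8$ is exactly the one at which the moments of $\CLE_4$ diverge. We therefore explore the gaskets only far from the marked points, in a way that still separates them, see Lemma~\ref{lem::separate}.
\end{itemize}
The theorem concerns the continuum model: we do not prove convergence of the lattice correlations. The endpoint $g=4$ is excluded because Lemma~\ref{lem::moment} needs $L<2\pi$.

\subsection{Brownian motion representation}
Let $D$ be an open set with simply connected components, containing $u_1,\ldots,u_n$. For a loop, let $N$ be the number of marked points around which its winding number is odd. With $\blm_D$ the Brownian loop measure in $D$, define the \emph{reduced winding energy}
\begin{equation}\label{eqn::energy}
\LE(D;\bs u)=\int 2\lfloor N/2\rfloor\,\ud\blm_D-\frac18\sum_{j=1}^n\log\CR(D;u_j).
\end{equation}
It takes the place of the reduced Green's energy in~\cite{LLW}.

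\begin{theorem}\label{thm::Brownian}
For distinct points $u_1,\ldots,u_n\in\HH$, we have $\exp(\LE(\HH;\bs u))=\LZ(\bs u)$.
\end{theorem}

The proof is in Section~\ref{sec::Brownian}. Since $2\lfloor N/2\rfloor=N-\one\{N\text{ odd}\}$, the LHS is a renormalized $n$-point function of the winding parity field of the critical loop soup, a field of the type studied in~\cite{BCL}. The case $n=2$ was computed in~\cite{AL}.

\subsection{Consequences: whole-plane asymptotic}
Let $n=2m$, let $w_1,\ldots,w_n\in\C$ be distinct, and set $Q(w)=\prod_j(w-w_j)$. For a complex polynomial $q$ of degree at most $m-2$, write
\[\kappa_j(q)=\frac2\pi\Im\int_{w_1}^{w_j}\frac{q(w)\,\ud w}{\sqrt{Q(w)}}.\]
The polynomials for which all $\kappa_j(q)$ are integers form a lattice $\Lambda$ in the coefficient space $\C^{m-1}$. The lattice, and the parities of the $\kappa_j$ on it, do not depend on the paths. Let $|\Lambda|$ be its covolume, with $|\Lambda|=1$ if $m=1$.

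\begin{proposition}\label{prop::plane}
Assume that $n=2m$ and $|I|$ are even. Take $\Omega=\{\Im w>-R\}$ with marked points $w_1,\ldots,w_n$. As $R\to\infty$, the correlation~\eqref{eqn::main} converges to
\begin{equation}\label{eqn::plane}
\left(\frac{2^{m-1}|\Lambda|}{g}\right)^{\frac12}\prod_{j<l}|w_j-w_l|^{-\frac14}\sum_{q\in\Lambda}(-1)^{\sum_{j\in I}\kappa_j(q)}\exp\left(-\frac g\pi\int_\C\frac{|q(w)|^2}{|Q(w)|}\,\ud^2w\right).
\end{equation}
\end{proposition}

This is proved in Section~\ref{sec::asymp}. For $n=2$ the limit is $g^{-1/2}|w_1-w_2|^{-1/4}$. For $n=4$, let $2\omega$ and $2\omega\tau$ generate the periods of $\ud w/\sqrt Q$, with $\Im\tau>0$. Then~\eqref{eqn::plane} with $I=\emptyset$ becomes
\[\frac{\pi}{|\omega|\sqrt{2g\Im\tau}}\prod_{j<l}|w_j-w_l|^{-\frac14}\sum_{a,b\in\Z}\exp\left(-\frac{\pi g|a+b\tau|^2}{2\Im\tau}\right).\]
This is the four-spin function of~\cite{Zam86,DFMS}, written before Poisson summation.

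\paragraph*{Outline.}
Section~\ref{sec::pre} collects the known results we use and introduces branched harmonic functions. Section~\ref{sec::Brownian} proves Theorem~\ref{thm::Brownian}, Section~\ref{sec::levellines} proves Theorem~\ref{thm::main}, and Section~\ref{sec::asymp} proves Proposition~\ref{prop::plane}.

\section{Preliminaries}\label{sec::pre}

\subsection{Level lines and two-valued sets}

\paragraph*{Conformal radius and Green's function.}
We have $\CR(\HH;z)=2\Im z$. If $d$ is the hyperbolic distance between $z$ and $w$ in $D$, then $\Green(D;z,w)=\log\coth(d/2)$. When $D$ is disconnected, both quantities refer to its components, and $\Green$ vanishes between different components.

Let $\phi_t:D_t\to\HH$ be a Loewner chain, with $\partial_t\phi_t=2/(\phi_t-W_t)$. Write $\pk_t(z)=\Im\phi_t(z)/|\phi_t(z)-W_t|^2$. Then
\begin{equation}\label{eqn::Hadamard}
\partial_t\log\CR(D_t;z)=-4\pk_t(z)^2,\qquad \partial_t\Green(D_t;z,w)=-4\pk_t(z)\pk_t(w).
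\end{equation}

\paragraph*{Level lines.}
The facts in this paragraph are in~\cite{SS,WW}. Consider a GFF in $\HH$ with mean
\begin{equation}\label{eqn::h}
h(z)=h(\infty)+\sum_{k\ge0}s_k\arg(z-x_k),\qquad x_k,s_k\in\R,\quad\sum_{k\ge0}s_k=0,
\end{equation}
where the sum is finite. If $s_0=\pm1$, the level line from $x_0$ is driven by
\begin{equation}\label{eqn::SDE}
\ud W_t=2\,\ud B_t+\sum_{k\ge1}\frac{2s_0s_k}{W_t-V_t^k}\,\ud t,\qquad \ud V_t^k=\frac{2\,\ud t}{V_t^k-W_t},
\end{equation}
started from $(x_0,x_1,\ldots)$. Given the curve up to time $t$, the field is a GFF in its complement. Its mean $h_t$ has the boundary values of $h$ on $\R$, and constant values $c$ and $c+\pi$ on the two sides of the curve. In the coordinate $\phi_t$, it is~\eqref{eqn::h} with the points $W_t,V_t^k$. The processes $h_t(z)$ are continuous martingales with
\begin{equation}\label{eqn::bracket}
\ud\langle h(z)\rangle_t=-\ud\log\CR(D_t;z),\qquad \ud\langle h(z),h(w)\rangle_t=-\ud\Green(D_t;z,w),
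\end{equation}
and $h_t(z)$ stays constant once $z$ is swallowed. We need three types of level lines.
\begin{enumerate}
\item[(a)] The boundary value is $\pi$ on a bounded interval and $0$ elsewhere, and $c=0$. The line is an $\SLE_4$ between the endpoints of the interval.
\item[(b)] The boundary value is a constant $v\in(c,c+\pi)$. The line is an $\SLE_4(\rho;-2-\rho)$ from $0$ to $\infty$, with $\rho\in(-2,0)$. Each given point is swallowed in finite time into a \emph{pocket}: a domain with boundary value $v$ on one arc and $c'\in\{c,c+\pi\}$ on the other.
\item[(c)] The domain is a pocket, mapped to $\HH$ so that the arc with value $v$ is bounded. The line joins the endpoints of this arc and has value $c'$ on the side facing $\infty$. It is an $\SLE_4(\rho)$ with $\rho\in(-2,0)$. It touches $\R$ only on the bounded arc, at points accumulating at its target. The unbounded complementary component has boundary value $c'$, and the others are pockets.
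\end{enumerate}
All three are simple continuous curves. In (b) and (c), force points start next to $x_0$, equation~\eqref{eqn::SDE} holds in integrated form, and the collision times have zero Lebesgue measure.

\begin{lemma}[{\cite[Section~6]{ASW}}]\label{lem::TVS}
For a boundary value $v\in(c,c+\pi)$, the set $\A\{c,c+\pi\}$ is obtained by drawing a line of type (b) and then, repeatedly, a line of type (c) in each pocket. For boundary value $\pi$ and $L\in(\pi,2\pi)$, the set $\A\{0,L\}$ is obtained by sampling, repeatedly, $\A\{L-\pi,L\}$ in the components with value $\pi$ and $\A\{0,\pi\}$ in those with value $L-\pi$. Almost surely, the component of a given point is final after finitely many lines.
\end{lemma}
All boundary values met in this construction of $\A\{0,L\}$ lie in $[0,L]$.

\begin{lemma}[\cite{SSW,She,SW,WeWu,ASW}]\label{lem::CLE}
The gasket $\A\{-\pi,\pi\}$ of a zero-boundary GFF in $D$ has the following properties.
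\begin{enumerate}
\item[(1)] If $O$ is the hole containing $z$, then $\log(\CR(D;z)/\CR(O;z))$ is distributed as the exit time of standard Brownian motion from $(-\pi,\pi)$. Hence $\PP[\CR(O;z)\le\eps]$ is at most $\frac4\pi(\eps/\CR(D;z))^{1/8}$, and the ratio of the two tends to $1$ as $\eps\to0$.
\item[(2)] The holes are distributed as the interiors of the outer boundaries of the outermost clusters of a Brownian loop soup of intensity $\frac12\blm_D$.
\item[(3)] For $D=\HH$, the gasket can be explored by symmetric $\SLE_4(-2)$. This is a Loewner chain with a continuous pair $(W,V)$ started at $(0,0)$, such that $(W-V)/2$ is a standard Brownian motion. Equation~\eqref{eqn::SDE} holds with $s_0=1$, $s_1=-1$ while $W\ne V$, and each excursion of $W-V$ traces the boundary of a hole. At a stopping time $T$, the field in $D_T$ is a GFF with mean $h_T=\arg(\phi_T-W_T)-\arg(\phi_T-V_T)$. The current loop is completed by a line of type (a), up to the sign of the field. Given this line, the holes in the unbounded remaining component form a $\CLE_4$ there.
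\end{enumerate}
\end{lemma}

\subsection{Measures on Brownian paths}
We use the loop measure of~\cite{LW}. It is conformally invariant and compatible with restriction. In a bounded domain, the loops of diameter at least $\delta>0$ have finite mass.

Let $\PP^{z\to x}$ be the law of Brownian motion from $z$ conditioned to leave $\HH$ at $x$. The bubble measure is $\bub_x=\lim_{\eps\to0}\eps^{-2}\PP^{x+\ii\eps\to x}$. For a Loewner chain generated by a simple curve in $\HH$, the loops that hit the curve decompose as
\begin{equation}\label{eqn::bubble}
\blm_\HH-\blm_{D_t}=2\int_0^t\phi_s^{-1}\circ\bub_{W_s}\,\ud s,
\end{equation}
see~\cite{LW} or~\cite[Chapter~5]{Law}.

A loop contributes to the integral in~\eqref{eqn::energy} only if it surrounds two marked points. This integral is therefore finite, nonnegative, conformally invariant, increasing in $D$ and additive over components. In the unit disc, the mass of loops surrounding both $0$ and $r$ tends to zero as $r\to1$. So the integral tends to zero when all hyperbolic distances between the marked points tend to infinity.

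\subsection{Branched harmonic functions}
Fix $\bs u$ in $\HH$ and $h$ as in~\eqref{eqn::h}. \emph{We always assume that $n$ is even or $h(\infty)=0$.} For a real polynomial $p$ of degree at most $n-2$, with $p=0$ if $n\le1$, set
\begin{equation}\label{eqn::J}
J(z)=\frac1{y(z)}\Bigg(p(z)+\sum_k\frac{s_k\,y(x_k)}{z-x_k}\Bigg),\qquad J^0(z)=\sum_k\frac{s_k}{z-x_k}.
\end{equation}
The function $J-J^0$ is holomorphic near $\R$ and real on $\R$. Hence
\[H(z)=h(z)+\Im\int_0^z(J-J^0)\]
is harmonic near $\R$, with the same boundary values as $h$. We call this the \emph{principal branch}. It continues along all paths in $\HH\setminus\bs u$, and $|\nabla H|=|J|$. Each branch has a limit $v$ at $u_j$, and one turn around $u_j$ changes it into $2v-H$. Let $v_j$ be the limit of the principal branch along $\cut_j$. For $n=0$ we have $H=h$.

\begin{lemma}\label{lem::param}
The map $p\mapsto(v_1,\ldots,v_n)$ is an affine bijection onto $\{\bs v\in\R^n:\sum_j(-1)^jv_j=0\}$.
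\end{lemma}
\begin{proof}
A large semicircle is homotopic in $\HH\setminus\bs u$ to a path along $\R$ with a detour around each arc $\cut_j$. Since $J=O(|z|^{-2})$, the composition of the $n$ reflections $x\mapsto2v_j-x$ fixes $h(\infty)$. This composition is $x\mapsto(-1)^nx\pm2\sum_j(-1)^jv_j$, so the alternating sum vanishes.

If two polynomials give the same $\bs v$, the difference of the two functions changes sign around each $u_j$. Its absolute value is bounded, subharmonic and zero on $\R$, so it vanishes. Thus the map is injective. The two spaces have the same dimension.
\end{proof}

\paragraph*{Instantons.}
We call $H$ an \emph{instanton} if all $v_j$ lie in $L\Z$. Its monodromy then lies in the group $\mathcal W$ generated by the reflections at the points of $L\Z$. This group preserves $2L\Z$ and $L+2L\Z$, so neither the notion of instanton nor the parity of $v_j/L$ depends on the arcs. Set
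\[\chi_I(H)=\prod_{j\in I}(-1)^{v_j/L},\qquad S(H)=\frac1{4\pi}\int_\HH\left(|J|^2-|J^0|^2\right)\ud^2z.\]
The integrand is $O(1+\sum_k|z-x_k|^{-1})$ near $\R$. Hence $S$ is finite, and it is continuous in all parameters, also when some of the $x_k$ collide.

The differentials $J\,\ud z$ in~\eqref{eqn::J} are the odd real differentials on the curve $y^2=P$ whose only poles are simple ones over the $x_k$, with residue $s_k$ on the principal sheet. If $n$ is even, this description is invariant under automorphisms of $\HH$. The same holds for every $n$ if $h\equiv0$, up to the sign of the branch. In these two cases we define instantons, $\chi_I$ and $S$ in any simply connected domain $D$ by conformal invariance.

For $h\equiv0$ in $\HH$, the instantons are given by $J=2\sqrt g\,p_{\bs k}/y$. Therefore
\[\Theta_I(D;\bs u):=\sum_H\chi_I(H)\,\ee^{-S(H)},\]
where $H$ runs over the instantons for $h\equiv0$, is a conformal invariant which equals~\eqref{eqn::Theta} for $D=\HH$. The lattice $\{p_{\bs k}\}$ has covolume $|\det A|^{-1}$, so $\LZ$ does not depend on the arcs either.

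\paragraph*{Folding.}
Write $[x]=\operatorname{dist}(x,2L\Z)\in[0,L]$. This map is invariant under $\mathcal W$. So for an instanton $H$, the function $[H]$ is single-valued and continuous on $\HH$.

\begin{lemma}\label{lem::fold}
Suppose that $0\le h\le L$ and that $H$ is an instanton. Then $\psi=[H]-h$ vanishes on the boundary, and
\[S(H)=\frac1{4\pi}\int_\HH|\nabla\psi|^2\,\ud^2z\ge0.\]
\end{lemma}
\begin{proof}
Almost everywhere $|\nabla[H]|=|\nabla H|$, so $|J|^2-|J^0|^2=|\nabla\psi|^2+2\nabla h\cdot\nabla\psi$. Folding is $1$-Lipschitz and fixes $h$. Hence $|\psi|\le|H-h|=O(\Im z)$ locally near $\R$, and $\psi=O(1/|z|)$ at infinity. Integrate over the half-disc of radius $1/r$, with half-discs of radius $r$ around the $x_k$ removed. By Green's formula, the integral of $\nabla h\cdot\nabla\psi$ is $O(r)$. Now let $r\to0$.
\end{proof}

\begin{lemma}\label{lem::theta}
If all hyperbolic distances between the marked points are at least $d>0$, then
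\[|\Theta_I(D;\bs u)-1|\le\sum_{k\ge1}(2k+3)^{n-1}\ee^{-k^2gd/4}.\]
\end{lemma}
\begin{proof}
Let $H\ne0$ be an instanton for $h\equiv0$ in $\HH$. Some $v_j$ is a nonzero multiple of $L$, so $[H]$ takes the value $L$. Let $U$ be a component of $\{[H]>L/2\}$, with its bounded complementary components filled in. It is simply connected and relatively compact in $\HH$, and $[H]=L/2$ on $\partial U$.

Suppose that $U$ contains at most one marked point. Then $H$ is a single-valued harmonic function on $U$ or on its branched double cover, and this surface is conformally a disc. A collar of its boundary is connected and $[H]\to L/2$ there, so $H$ has a single limit at the boundary. Thus $H$ is constant, a contradiction.

So $U$ contains two marked points. We may place them at $\ii$ and $\ii\ee^{d'}$ with $d'\ge d$. Every semicircle $|z|=r$ with $1<r<\ee^{d}$ meets $\partial U$, so $[H]$ has total variation at least $L$ along it. Cauchy--Schwarz gives $\int|\nabla[H]|^2\ge L^2d/\pi$, that is, $S(H)\ge gd/4$.

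The instantons form a lattice of rank $n-1$ with Euclidean norm $\sqrt S$. By a volume comparison, at most $(2k+3)^{n-1}$ of them have norm at most $(k+1)\sqrt{gd/4}$. Summing over shells gives the bound.
\end{proof}

\section{Brownian motion representation}\label{sec::Brownian}
We prove Theorem~\ref{thm::Brownian} by showing that its two sides vary in the same way under a Loewner flow.

Differentiate~\eqref{eqn::J} in $x_k$ with $\bs v$ fixed. This gives $\partial_{x_k}J=s_k\mathsf B_{x_k}$, where
\begin{equation}\label{eqn::B}
\mathsf B_x(z)=\frac{y(x)}{y(z)}\left(\frac1{(z-x)^2}+\frac{(\log y)'(x)}{z-x}+r_x(z)\right),\qquad \Im\int_{\cut_j}\mathsf B_x=0\ \text{ for all }j,
\end{equation}
and $r_x$ is a real polynomial of degree at most $n-2$. Here the arcs are chosen not to start at $x$. Since $A$ is invertible, these conditions determine $\mathsf B_x$ from $x$ and $\bs u$ alone. Its residue at $x$ is zero, and we define $b(x;\bs u)$ by
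\[\mathsf B_x(z)=(z-x)^{-2}+b(x;\bs u)+O(z-x).\]
The next lemma is a form of Rauch's variational formulae~\cite{Rau}; compare~\cite{Zam87}.

\begin{lemma}\label{lem::varZ}
For a Loewner chain, until a marked point is swallowed,
\[\frac{\ud}{\ud t}\log\Big(\LZ(\phi_t(\bs u))\prod_j|\phi_t'(u_j)|^{1/8}\Big)=-b(W_t;\phi_t(\bs u)).\]
\end{lemma}
\begin{proof}
It is enough to take $t=0$ and $W_0=0$. Let $e$ run over the $2n$ roots of $P$, and set
\[\ell_1=(\log y)'(0)=-\frac12\sum_e\frac1e,\qquad \ell_2=(\log y)''(0)=-\frac12\sum_e\frac1{e^2}.\]
Expanding~\eqref{eqn::B} gives $b(0;\bs u)=r_0(0)-\frac12(\ell_1^2+\ell_2)$.

At $t=0$ we have $\partial_t\log(\phi_t(z)-\phi_t(e))=-2/(ze)$. Let $y_t$ be the function $y$ for the points $\phi_t(\bs u)$, and fix a real polynomial $p$ of degree at most $n-2$. The pull-back of $p\,\ud z/y_t$ by $\phi_t$ has time derivative
\[\left(\frac{2p'}z-\frac{2p}{z^2}-\frac{2\ell_1p}z\right)\frac{\ud z}y=\frac{\mathsf Mp}{y}\,\ud z-\frac{2p(0)}{y(0)}\,\mathsf B_0\,\ud z.\]
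Here $\mathsf M$ is the linear map on polynomials with $\mathsf M1=2r_0$ and $\mathsf Mz^m=2(m-1)z^{m-2}-2\ell_1z^{m-1}$ for $m\ge1$. Integrating along the arcs and using~\eqref{eqn::B}, we get $\partial_tA=A\mathsf M$. Thus
\[\partial_t\log|\det A|^{-1/2}=-\tfrac12\operatorname{tr}\mathsf M=-r_0(0).\]
The other factors of $\LZ$ form the product of $|e-e'|^{-1/8}$ over pairs of roots. Its logarithmic derivative is $\frac14\sum_{\{e,e'\}}(ee')^{-1}=\frac12\ell_1^2+\frac14\ell_2$. Finally, $\prod_j|\phi_t'(u_j)|^{1/8}$ contributes $\frac14\ell_2$. The three terms add up to $-b(0;\bs u)$.
\end{proof}

\begin{lemma}\label{lem::odd}
We have $2\,\bub_x[N\text{ is odd}]=-b(x;\bs u)$.
\end{lemma}
\begin{proof}
Let $f(z)=\Im\int^z\mathsf B_x$, where the integral starts on $\R\setminus\{x\}$. By~\eqref{eqn::B}, $f$ is an odd harmonic function on the double cover of $\HH$ branched at $\bs u$. It vanishes on the boundary away from $x$. So the ratio of $f(z)$ to $\Im z/|z-x|^2$ is bounded, and it tends to $1$ or $-1$ at $x$ according to the sheet.

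Along the lifted path, this ratio is a bounded martingale under $\PP^{x+\ii\eps\to x}$. Its limit is $(-1)^N$, where the path is closed by a vertical segment. Its initial value is $1+b(x;\bs u)\eps^2+O(\eps^3)$. Hence $2\,\PP^{x+\ii\eps\to x}[N\text{ is odd}]=-b(x;\bs u)\eps^2+O(\eps^3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm::Brownian}]
Take a constant driving function $W_t=x$. Apply~\eqref{eqn::bubble} and Lemmas~\ref{lem::varZ} and~\ref{lem::odd} to the single point $u_j$. They show that the loops which hit the slit and have odd winding number around $u_j$ have mass $\frac18\log(\CR(\HH;u_j)/\CR(D_t;u_j))$. Since $2\lfloor N/2\rfloor=N-\one\{N\text{ odd}\}$, it follows that
\[\LE(D_t;\bs u)-\LE(\HH;\bs u)=(\blm_\HH-\blm_{D_t})[N\text{ is odd}]=-\int_0^tb(x;\phi_s(\bs u))\,\ud s.\]
By conformal covariance and Lemma~\ref{lem::varZ}, the ratio $\exp(\LE(\HH;\bs u))/\LZ(\bs u)$ is constant along the flow of the vector field $(2/(u_j-x))_j$, for each $x\in\R$.

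These vector fields span $\C^n$ over $\R$. Indeed, if $\Re\sum_jc_j/(u_j-x)=0$ for all real $x$, then all $c_j$ vanish by uniqueness of partial fractions. The ratio is therefore locally constant, hence constant.

To find the constant, take $u_j=x_j+\ii\delta$ with $x_1<\cdots<x_n$ and vertical arcs, and let $\delta\to0$. The integral in~\eqref{eqn::energy} tends to zero. Also $A_{jm}\to x_j^m/\prod_{l\ne j}|x_j-x_l|$, so $|\det A|\to\prod_{j<l}|x_j-x_l|^{-1}$ by Vandermonde's formula. By~\eqref{eqn::Z}, the ratio tends to $1$.
\end{proof}

\section{Level lines and spin correlations}\label{sec::levellines}
By Theorem~\ref{thm::Brownian}, the RHS of~\eqref{eqn::main} equals $\Phi_I(\Omega;\bs u)$, where
\[\Phi_I(D;\bs u)=\exp(\LE(D;\bs u))\,\Theta_I(D;\bs u).\]
If $D$ is disconnected, $\Theta_I$ denotes the product over its components, each with the marked points it contains. We construct the martingale in Section~\ref{subsec::mart}. In Section~\ref{subsec::cascade} we deduce a cascade relation for $\Phi_I$, and in Section~\ref{subsec::proof} we iterate it.

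\subsection{Martingale observable}\label{subsec::mart}

\begin{lemma}\label{lem::varS}
For fixed $\bs v$, the quantity $S(H)$ is a smooth function of $\bs u$ and the $x_k$, also where some of the $x_k$ coincide. When the $x_k$ are distinct, $\mathsf T=J^2-(J^0)^2$ is a rational function vanishing at infinity, with at most simple poles at the points $e\in\{u_j,\bar u_j,x_k\}$, and
\begin{equation}\label{eqn::varS}
-\ud S=\frac14\sum_e\operatorname{res}_e\mathsf T\;\ud e.
\end{equation}
\end{lemma}
\begin{proof}
The properties of $\mathsf T$ follow from~\eqref{eqn::J}. Let $\xi$ be a smooth compactly supported vector field on $\C$, symmetric under conjugation and constant near each $e$. Move the points by $f_s=\mathrm{id}+s\xi$, and let $H_s$ be the corresponding function with the same $\bs v$. Let $\mathcal D$ denote the Dirichlet integral on $\HH$, regularized by removing half-discs of radius $r$ around the jump points, subtracting $\pi\sum_ks_k^2\log(1/r)$ and letting $r\to0$. A change of variables gives
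\[\mathcal D(H\circ f_s^{-1})=\mathcal D(H)+2s\Re\int_\HH J^2\,\bar\partial\xi\,\ud^2z+O(s^2).\]
The difference $H\circ f_s^{-1}-H_s$ changes sign around each branch point, vanishes on $\R$ and is smooth at the jump points. By Green's formula it is orthogonal to $H_s$. Its Dirichlet integral is $O(s^2)$, because $p$ depends smoothly on $s$. Hence $\mathcal D(H_s)$ has the same first-order expansion.

The same argument applies to $h$, and $4\pi S=\mathcal D(H)-\mathcal D(h)$. Therefore
\[4\pi\,\partial_sS=\int_\C\mathsf T\,\bar\partial\xi\,\ud^2z=-\pi\sum_e\xi(e)\operatorname{res}_e\mathsf T,\]
which is~\eqref{eqn::varS}. The residue at $x_k$ is $2s_k(J-J^0)(x_k)$. All residues thus extend smoothly to collisions of the $x_k$. As $S$ is continuous, it is smooth there too.
\end{proof}

Let $H$ be an instanton, and run a Loewner chain with points $W_t,V_t^k$. Until a marked point is swallowed, let $H_t$ be the instanton for $(D_t,h_t;\bs u)$ with the same values $\bs v$. It is defined in the coordinate $\phi_t$, with the arcs deformed continuously. Set
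\[M_t(H)=\exp\big(\LE(D_t;\bs u)-S(H_t)\big).\]
One may think of $M_t/M_0$ as the density of the level line of a branched GFF with mean $H$. We will not need to construct that field.

\begin{lemma}\label{lem::mart}
Under~\eqref{eqn::SDE}, the process $M_t(H)$ is a local martingale until a marked point is swallowed or the curve ends.
\end{lemma}
\begin{proof}
Changing the signs of $h$ and $H$ if necessary, assume $s_0=1$. Since $S$ is smooth, It\^o's formula applies, and it suffices to compute the drift when the points are distinct. Expand at $W=W_t$:
\[J=\frac1{z-W}+\alpha_0+\alpha_1(z-W)+\cdots,\qquad J^0=\frac1{z-W}+\beta_0+\beta_1(z-W)+\cdots.\]
The drift of $W$ is $2\beta_0$. Write $b=b(W_t;\phi_t(\bs u))$. From $\partial_WJ=\mathsf B_W$ we get $\partial_W\alpha_0=\alpha_1+b$, and similarly $\partial_W\beta_0=\beta_1$. By~\eqref{eqn::varS},
\[-\partial_WS=\tfrac12(\alpha_0-\beta_0),\qquad -\partial_W^2S=\tfrac12(\alpha_1-\beta_1+b).\]
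Every other point $e$ moves with velocity $2/(e-W)$. The constant term of $\mathsf T$ at $W$ is $\sum_{e\ne W}\operatorname{res}_e\mathsf T/(W-e)$. So these motions change $-S$ at the rate $-\frac12(\alpha_0^2+2\alpha_1-\beta_0^2-2\beta_1)$. The drift of $\ee^{-S}$, divided by $\ee^{-S}$, is therefore
\[(\alpha_1-\beta_1+b)+\tfrac12(\alpha_0-\beta_0)^2+\beta_0(\alpha_0-\beta_0)-\tfrac12(\alpha_0^2+2\alpha_1-\beta_0^2-2\beta_1)=b.\]
By Theorem~\ref{thm::Brownian} and Lemma~\ref{lem::varZ}, we have $\partial_t\LE(D_t;\bs u)=-b$. The two drifts cancel.
\end{proof}

We next find the terminal value. Let $\eta$ be a line of type (a), (b) or (c), with $[c,c+\pi]\subset[0,L]$ and $n\ge1$. Let $\tau$ be the first time at which it swallows a marked point or ends. Write $D''=D_\tau$, and let $D'$ be the component cut off at time $\tau$, which may be empty. Denote by $\bs u'$ and $\bs u''$ the marked points in these two domains.

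For $t$ close to $\tau$, we may use fixed arcs, each lying in $D'$ or in $D''$. The arcs in $D'$ are consecutive. We say that $H$ \emph{splits} if its monodromy around $\bs u'$ is trivial. This means that $\bs u'$ has an even number of points and that the alternating sum of their values $v_j$ is zero. By Lemma~\ref{lem::param}, the values $v_j$ then define instantons $H'$ for $(D',h_\tau;\bs u')$ and $H''$ for $(D'',h_\tau;\bs u'')$.

If $|\bs u'|$ is even, $H\mapsto(H',H'')$ is a bijection from the instantons that split onto all such pairs, and $\chi_I(H)=\chi_I(H')\chi_I(H'')$. If $|\bs u'|$ is odd, no instanton splits.

\begin{lemma}\label{lem::terminal}
If $H$ splits, then
\[\lim_{t\uparrow\tau}M_t(H)=\exp\big(\LE(D';\bs u')-S(H')\big)\exp\big(\LE(D'';\bs u'')-S(H'')\big).\]
Otherwise the limit is zero.
\end{lemma}
\begin{proof}
The domains $D_t$ decrease to $D'\cup D''$, so $\LE(D_t;\bs u)\to\LE(D';\bs u')+\LE(D'';\bs u'')$ by~\eqref{eqn::energy}. It remains to study $S(H_t)$. Write $x=\eta(\tau)\in\R$, and let $\delta=\operatorname{diam}\eta[t,\tau]$, which tends to zero.

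\medbreak
Suppose first that $H$ splits. Choose a closed smooth disc $K'\subset D'$ around $\bs u'$, empty if $\bs u'$ is. Choose a closed piecewise smooth Jordan region $K''$ in $D''$ around $\bs u''$ which contains a neighborhood of $\infty$ and meets $\partial D''$ only in an arc around $\infty$. Set $K=K'\cup K''$.

The principal branch of $H_t$ is single-valued on $D_t\setminus K$, and $H_t-h_t$ vanishes on $\partial D_t$. So $m_t=\sup_{D_t\setminus K}|H_t-h_t|$ is attained on $\partial K$. On $D'$, the functions $H_t$ and $H'$ have the same monodromy, so $|H_t-H'|$ is single-valued, bounded and subharmonic. Its boundary values are at most $m_t+L$ on $\eta[t,\tau]$ and zero elsewhere. The same holds for $|H_t-H''|$ on $D''$. The harmonic measure of $\eta[t,\tau]$ is $O(\delta)$ near $K$. Hence both differences are $O(\delta)(m_t+L)$ there.

This gives $m_t\le C+O(\delta)(m_t+L)$, so $m_t$ is bounded. Consequently $H_t\to H'$ uniformly near $K'$ and $H_t\to H''$ uniformly near $K''$. The derivatives converge as well, on the double cover and, by reflection, up to the real line. Green's formula gives
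\[4\pi S(H_t)=\int_K\left(|\nabla H_t|^2-|\nabla h_t|^2\right)+\int_{\partial K}(H_t-h_t)\,\partial_\nu(H_t+h_t),\]
where $\nu$ is the normal pointing into $K$. The same formula holds for $H'$ with $K'$ and for $H''$ with $K''$. Thus $S(H_t)\to S(H')+S(H'')$.

\medbreak
Suppose now that $H$ does not split, and that $S(H_t)$ stays bounded along a sequence $t\uparrow\tau$. For $r\in(\delta^{2/3},\delta^{1/3})$, follow the circle $|z-x|=r$ from each of the points $x\pm r$ until it first meets $\eta[0,t]$. This gives a crosscut of $D'$ and a crosscut of $D''$. For $t$ close to $\tau$, the part of $D_t$ between them is simply connected and contains no marked point. Continue the principal branch across this part, from $\R$ to $\eta$. It arrives as the image of the principal branch under some $w\in\mathcal W$. Since $H$ does not split, $w\ne\mathrm{id}$.

Each crosscut runs from a boundary value $a$ on $\R$ to a boundary value $a'\in\{c,c+\pi\}$ on $\eta$, and both values of $a'$ occur. For type (a) we have $a=a'$. For types (b) and (c) we have $a=v\in(c,c+\pi)$. In every case, the segment $[a,a']$ meets $L\Z$ at most at $a'$.

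Brownian motion in $\HH$ started on the crosscuts hits $\eta[t,\tau]$, or reaches a fixed distance from $x$, with probability $o(1)$. So on each crosscut, $h_t$ lies within $o(1)$ of $[a,a']$. By Lemma~\ref{lem::fold}, the function $\psi_t=[H_t]-h_t$ has bounded Dirichlet integral and vanishes on the boundary. Since $\int\ud r/r\to\infty$ over our range of radii, Cauchy--Schwarz gives an $r$ for which $\psi_t=o(1)$ on both crosscuts.

Along each of these crosscuts, the continued branch moves from $a$ to $w(a')$, while its fold stays within $o(1)$ of $[a,a']$. If $a'\notin L\Z$, the branch cannot leave $(0,L)$. If $a'\in L\Z$, it cannot leave $(a'-L,a'+L)$. In both cases $w(a')=a'$. So $w$ fixes both $c$ and $c+\pi$, which contradicts $w\ne\mathrm{id}$. Hence $S(H_t)\to\infty$.
\end{proof}

\subsection{Cascade relation}\label{subsec::cascade}
Consider a zero-boundary GFF in a simply connected domain $D$ with marked points $\bs u$. Identify $D$ with $\HH$ by a conformal map, and fix $\rho\in(0,1)$ such that $|u_j|\ge\rho$ for all $j$. A \emph{move} consists of three steps.
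\begin{enumerate}
\item[(1)] Run the exploration of Lemma~\ref{lem::CLE}(3) until the first time $T$ at which $\max(|W_t|,|V_t|,\sqrt t)=\rho/10$.
\item[(2)] Complete the current loop.
\item[(3)] Inside this loop, where the boundary value is $\pm\pi$, sample the two-valued set with values $0$ and $\pm L$.
\end{enumerate}
The Loewner equation gives, for $t\le T$ and $x\in[-\rho/10,\rho/10]$,
\begin{equation}\label{eqn::far}
\tfrac12|u_j|\le|\phi_t(u_j)-x|\le2|u_j|,\qquad \tfrac12\Im u_j\le\Im\phi_t(u_j)\le\Im u_j.
\end{equation}
In particular, no marked point is swallowed in step (1).

Let $\LG_T$ be the $\sigma$-field generated by step (1). Let $\hat D$ be the union of the unbounded component left by step (2) and the new cells created in step (3). Let $\hat h\in\{0,\pm L\}$ be the mean of the field on $\hat D$. We call the move \emph{even} if every new cell contains an even number of marked points.

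The next estimate uses the martingale of~\cite{LLW} with imaginary charges $\pm\ii\gamma$. We bound its Green's function terms instead of keeping them exactly.

\begin{lemma}\label{lem::moment}
Fix $\gamma\in(1/2,\pi/L)$, and set $\Delta_j=\log(\CR(D_T;u_j)/\CR(\hat D;u_j))$. Then
\[\E[\Delta_j\mid\LG_T]\le L|h_T(u_j)|,\qquad \E\Big[\exp\Big(\frac{\gamma^2}2\sum_j\Delta_j\Big)\Bigm|\LG_T\Big]\le C.\]
The constant $C$ depends only on $n$, $g$, $\gamma$ and an upper bound for the $\Green(D;u_j,u_l)$, $j\ne l$.
\end{lemma}
\begin{proof}
By symmetry, assume $h_T\ge0$. By Lemma~\ref{lem::TVS}, steps (2) and (3) determine the components of the marked points through finitely many level lines, with all values in $[0,L]$. Draw them one after another. The means $X^j$ at the points $u_j$ are continuous martingales in $[0,L]$. By~\eqref{eqn::bracket}, $\langle X^j\rangle_\infty=\Delta_j$, and $\langle X^j,X^l\rangle$ is increasing and bounded by $\Green(D;u_j,u_l)$. The first bound follows from $\E[(X^j_\infty)^2\mid\LG_T]\le LX^j_0$.

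Since $\gamma L<\pi$, the number $C_0=\gamma^2\tan^2(\gamma L/2)$ is finite. By It\^o's formula,
\[\prod_j\cos\big(\gamma(X^j-L/2)\big)\times\exp\Big(\frac{\gamma^2}2\sum_j\langle X^j\rangle-C_0\sum_{j<l}\langle X^j,X^l\rangle\Big)\]
is a positive local supermartingale. Each cosine is at least $\cos(\gamma L/2)>0$, so Fatou's lemma gives the second bound.
\end{proof}

\begin{proposition}\label{prop::cascade}
For every move,
\[\Phi_I(D;\bs u)=\E\Big[\one\{\text{the move is even}\}\prod_{j\in I}(-1)^{\hat h(u_j)/L}\;\Phi_I(\hat D;\bs u)\Big].\]
\end{proposition}
\begin{proof}
We begin with step (1). Fix an instanton $H$ for $h\equiv0$, and set $Y_t=M_t(H)+M_t(-H)$. On $[0,T]$, the points $\phi_t(\bs u)$ stay in a compact set of configurations. Both $\phi_t(\bs u)$ and $\log|\phi_t'(u_j)|$ are Lipschitz in $t$. By Lemma~\ref{lem::varS}, $Y_t$ is a smooth function of these quantities and of $(W_t,V_t)$.

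Exchanging $W_t$ and $V_t$ changes the sign of $h_t$, and so exchanges the two terms of $Y_t$. When $W_t=V_t$, the value does not depend on the common position. Hence
\[Y_t=Y_t^0+O(|W_t-V_t|^2),\]
where $Y^0$ is Lipschitz in $t$ and the constants are deterministic.

Fix $r>0$, and cut $[0,T]$ at the times when $|W-V|$ alternately reaches $r$ and returns to $0$. By the upcrossing inequality, the expected number of intervals is $O(1/r)$. Over an interval from $r$ to $0$, the increment of $Y$ has mean zero by Lemma~\ref{lem::mart}. Over an interval from $0$ to $r$, it is at most a constant times the sum of $r^2$ and the length of the interval. The expected time that $|W-V|$ spends in $[0,r]$ is $O(r)$. Thus $\E[Y_T]-Y_0=O(r)$, and so $\E[Y_T]=Y_0$. Since $\chi_I(-H)=\chi_I(H)$, summing over $H$ gives
\begin{equation}\label{eqn::step1}
\Phi_I(D;\bs u)=\sum_H\chi_I(H)\,\E[M_T(H)],
\end{equation}
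and the sum converges absolutely.

For steps (2) and (3), assume $h_T\ge0$ and draw the level lines as in Lemma~\ref{lem::moment}. Follow a fixed $H$. Each time marked points are cut off, replace the instanton by the pair $(H',H'')$ if it splits, and give it weight zero from then on if it does not. Let $M$ be the product of $\exp(\LE-S)$ over the current components. While the weight is nonzero, every component inside the loop has an even number of marked points. So the changes of coordinates between lines are allowed.

By Lemma~\ref{lem::mart}, $M$ is a local martingale between these times, and by Lemma~\ref{lem::terminal} it is continuous at them. Lemma~\ref{lem::fold} and the monotonicity of the integral in~\eqref{eqn::energy} give
\[0\le M\le C\prod_j\CR(\hat D;u_j)^{-1/8}.\]
The RHS is integrable by Lemma~\ref{lem::moment}, because $\gamma^2/2>1/8$. Therefore $M_T(H)$ is the conditional expectation of the final value of $M$.

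If the move is not even, an odd number of points is cut off at some time, and every $H$ ends with weight zero. If the move is even, the surviving $H$ are in bijection with the families of instantons of the components of $\hat D$. In a component with boundary value $\hat h$, these are the instantons for boundary value $0$ shifted by $\hat h$. The shift produces the factors $(-1)^{\hat h(u_j)/L}$. Inserting this into~\eqref{eqn::step1} proves the claim.
\end{proof}

\subsection{Separation of the points and proof of Theorem~\ref{thm::main}}\label{subsec::proof}
Start from $\Omega_0=\Omega$. Given $\Omega_m$, perform a move in one component containing at least two marked points, for the field minus its constant boundary value. Let $\Omega_{m+1}$ be the union of the resulting components that contain marked points, together with the untouched ones. If the points are already in distinct components, do nothing. Let $\mathcal F_m$ be generated by the first $m$ moves, and let $h_m\in L\Z$ be the mean of the field on $\Omega_m$.

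\begin{lemma}\label{lem::separate}
The moves can be chosen so that $\Green(\Omega_m;u_j,u_l)\to0$ almost surely for all $j\ne l$, and
\[\E\Big[\sup_m\prod_j\CR(\Omega_m;u_j)^{-1/8}\Big]<\infty.\]
\end{lemma}
\begin{proof}
The Green's functions decrease, so they are bounded by their initial maximum $G_*$. The constants below depend only on $n$, $g$ and $G_*$.

Choose the pair $(j,l)$ for which $G=\Green(\Omega_m;u_j,u_l)$ is largest, and let $d$ be their hyperbolic distance. Then $G\asymp\ee^{-d}$. The geodesic segment from $u_j$ to $u_l$ is not covered by the balls of radius $d/(2n)$ around the marked points. Pick a point $o$ on it outside these balls. Map the component onto $\HH$, sending $o$ to $\ii$. After a rotation about $\ii$, all its marked points have modulus at least some $\rho\in(0,1)$ depending only on $n$. Perform the move in this coordinate. The law of $T$ is then the same for all moves, and $T>0$.

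Let $d_k\ge d/(2n)$ be the distance from $o$ to a marked point $u_k$ of this component. Since $\cosh d_k=(1+|u_k|^2)/(2\Im u_k)$, the bounds~\eqref{eqn::far} give
\[\pk_t(u_k)\asymp\ee^{-d_k}\quad\text{for }t\le T,\qquad |h_T(u_k)|\le C\ee^{-d_k}.\]
As $d_j+d_l=d$, equation~\eqref{eqn::Hadamard} shows that step (1) lowers $G$ by at least $cTG$.

Let $\Delta=\sum_k\log(\CR(\Omega_m;u_k)/\CR(\Omega_{m+1};u_k))$, and let $\E'$ denote expectation given $\mathcal F_m$ and step (1). By~\eqref{eqn::Hadamard} and Lemma~\ref{lem::moment},
\[\E'[\Delta]\le CG^{1/(2n)},\qquad \E'[\ee^{\gamma^2\Delta/2}]\le C.\]
Take $\theta\in(0,1)$ with $(1-\theta)\gamma^2/2>1/8$. Then $\ee^{\Delta/8}-1\le C\Delta^\theta\ee^{(1-\theta)\gamma^2\Delta/2}$. With $a=\theta/(2n)$, H\"older's inequality gives
\[\E'[\ee^{\Delta/8}]\le\exp(C_1G^a).\]

Define $U_m=\sum_{k<k'}\Green(\Omega_m;u_k,u_{k'})^a$. Then $U_m-U_{m+1}\ge c_1TG^a$. Since $G$ was the largest Green's function, $\E[U_m]$ decays geometrically. This proves the first claim.

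For the second, choose $\lambda$ so large that $\E[\exp(-\lambda c_1TG_*^a)]\le\exp(-C_1G_*^a)$. By Jensen's inequality, the same bound holds with $G_*$ replaced by any $G\le G_*$. It follows that
\[\ee^{\lambda U_m}\prod_k\CR(\Omega_m;u_k)^{-1/8}\]
is a supermartingale. The product increases with $m$, so monotone convergence finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm::main}]
Choose the moves as in Lemma~\ref{lem::separate}, and let $E_m$ be the event that the first $m$ of them are even. By Proposition~\ref{prop::cascade},
\[\one_{E_m}\prod_{j\in I}(-1)^{h_m(u_j)/L}\;\Phi_I(\Omega_m;\bs u)\]
is a martingale. By~\eqref{eqn::energy} and Lemma~\ref{lem::theta}, it is bounded by $C\prod_j\CR(\Omega_m;u_j)^{-1/8}$. So it is uniformly integrable.

The conformal radii have positive limits. Hence the component of $u_j$ in $\Omega_m$ converges in the Carath\'eodory sense to a domain $D^j\ni u_j$. These domains are disjoint because the Green's functions tend to zero.

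Let $O_j^m$ be the smallest cell containing $u_j$ that has been discovered after $m$ moves. By Lemma~\ref{lem::CLE}(1), the conformal radii of the successive cells around $u_j$ tend to zero. So $O_j^m$ is eventually equal to a cell $O_j$, with some height $k_jL$.

As $m\to\infty$, the integral in~\eqref{eqn::energy} tends to $0$, and $\Theta_I$ tends to $1$ by Lemma~\ref{lem::theta}. With $E=\cap_mE_m$, we obtain
\begin{equation}\label{eqn::limit}
\Phi_I(\Omega;\bs u)=\E\Big[\one_E\prod_{j\in I}(-1)^{k_j}\prod_{j=1}^n\CR(D^j;u_j)^{-1/8}\Big].
\end{equation}
The event $E$ says that each discovered cell other than $\Omega$ contains an even number of marked points. Counting from the innermost cells outwards, this holds exactly when each cell other than $\Omega$ appears an even number of times in the list $O_1,\ldots,O_n$.

\medbreak
Let $O_j'$ be the hole of $O_j$ containing $u_j$. We claim that, given $\mathcal F_\infty$, the $O_j'$ are distributed as the holes around the $u_j$ of independent copies of $\CLE_4$ in the $D^j$.

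By Lemma~\ref{lem::CLE}(2) and (3), the conditional law given $\mathcal F_m$ of the holes of the cells $O_j^m$ around the $u_j$ can be realized by a loop soup restricted to $\Omega_m$. By conformal invariance and Carath\'eodory convergence, the outermost cluster around $u_j$ is relatively compact in $D^j$ with probability tending to one. On that event, it is also the outermost cluster around $u_j$ of the soup restricted to $D^j$. These restrictions are independent. So the conditional laws converge in total variation to the stated product law. Since $O_j^m=O_j$ eventually, martingale convergence proves the claim. In particular, $O_j'$ contains no marked point other than $u_j$.

Let $\Sigma_\eps$ be the product of spins in~\eqref{eqn::main}, averaged over the signs $s(\cdot)$. Let $F_\eps$ be the event that $\CR(O_j';u_j)\le\eps$ for all $j$.
\begin{itemize}
\item Outside $F_\eps$, the spin at some $u_j$ is read from a cell inside $O_j'$. The sign of that cell appears only once, so $\Sigma_\eps=0$.
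\item On $F_\eps$, if $\eps<\min_j\CR(D^j;u_j)$, the spin at each $u_j$ is read from $O_j$. Then $\Sigma_\eps=\one_E\prod_{j\in I}(-1)^{k_j}$.
\end{itemize}
By the claim and Lemma~\ref{lem::CLE}(1), the quantity $(\frac\pi4\eps^{-1/8})^n\,\PP[F_\eps\mid\mathcal F_\infty]$ is at most $\prod_j\CR(D^j;u_j)^{-1/8}$, and converges to it as $\eps\to0$. This product is integrable by Lemma~\ref{lem::separate}, and $|\Sigma_\eps|\le\one_{F_\eps}$. By dominated convergence, $(\frac\pi4\eps^{-1/8})^n\,\E[\Sigma_\eps]$ tends to the RHS of~\eqref{eqn::limit}. This is~\eqref{eqn::main}.
\end{proof}

\section{Whole-plane asymptotic}\label{sec::asymp}

\begin{proof}[Proof of Proposition~\ref{prop::plane}]
We apply Theorem~\ref{thm::main} with $u_j=w_j+\ii R\in\HH$. Write $w=z-\ii R$ and $w^*=z+\ii R$. Then $P(z)=Q(w)\bar Q(w^*)$, where the bar conjugates the coefficients. Every real polynomial of degree at most $2m-2$ can be written uniquely as
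\[p(z)=\tilde q(w)(w^*)^m+\bar{\tilde q}(w^*)w^m,\qquad \tilde q(w)=\ii aw^{m-1}+q(w),\quad a\in\R,\quad\deg q\le m-2.\]
The resultant of $w^m$ and $(w^*)^m$ has modulus $(2R)^{m^2}$. Passing to real coordinates gives a factor $2^m$, and setting the coefficient of $z^{2m-1}$ to zero removes a factor $2$. So the map $(a,q)\mapsto p$ has Jacobian $2^{m-1}(2R)^{m^2}$.

For bounded $w$, the function $p/y$ converges to $\tilde q/\sqrt Q$. In $\HH$ we have $|w^*|\ge|w|$. So outside a fixed disc containing the $w_j$, and uniformly in $R$,
\begin{equation}\label{eqn::outer}
\frac py=\ii a\left(\frac1w-\frac1{w^*}\right)+O\left(\frac{|a|+\|q\|}{|w|^2}\right).
\end{equation}
Choose arcs that run vertically, side by side, up to that disc. Write $k_j=\frac2\pi\Im\int_{\cut_j}p\,\ud z/y$ and $\alpha=a\sqrt{\log R}$. As linear and quadratic forms in $(\alpha,q)$, we get from~\eqref{eqn::outer}
\begin{equation}\label{eqn::forms}
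\frac{k_1}{\sqrt{\log R}}\to-\frac2\pi\alpha,\qquad k_j-k_1\to\kappa_j(q),\qquad \int_\HH\frac{|p|^2}{|P|}\to2\pi\alpha^2+\int_\C\frac{|q|^2}{|Q|}.
\end{equation}

In particular $\sum_j(-1)^j\kappa_j=0$. If all $\kappa_j(q)$ vanish, then $|\Im\int_{w_1}^wq/\sqrt Q|$ is single-valued, bounded and subharmonic on $\C$, so $q=0$. Hence $(\kappa_2,\ldots,\kappa_{n-1})$ is a linear isomorphism from $\C^{m-1}$ onto $\R^{n-2}$, and $\Lambda$ is the preimage of $\Z^{n-2}$. Comparing Jacobians gives
\[|\det A|^{-1}=(1+o(1))\,2^{m-1}(2R)^{m^2}\frac{\pi|\Lambda|}{2\log R}.\]
The remaining factors of~\eqref{eqn::Z} equal $(1+o(1))(2R)^{-m^2/2}\prod_{j<l}|w_j-w_l|^{-1/4}$.

In~\eqref{eqn::Theta}, sum over $k_1\in\Z$ and over the differences $k_j-k_1$ for $2\le j\le n-1$. The sign depends only on the differences, because $|I|$ is even. By~\eqref{eqn::forms}, the exponent converges to a negative definite form in $k_1/\sqrt{\log R}$ and these differences, which gives a uniform Gaussian bound. The sum over $k_1$ is a Riemann sum. Therefore
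\[\frac{\Theta_I(\bs u)}{\sqrt{\log R}}\to\int_\R\ee^{-g\pi^2s^2/2}\,\ud s\times\sum_{q\in\Lambda}(-1)^{\sum_{j\in I}\kappa_j(q)}\exp\left(-\frac g\pi\int_\C\frac{|q|^2}{|Q|}\right).\]
The Gaussian integral equals $\sqrt{2/(\pi g)}$. Multiplying by the asymptotic of $\LZ$ gives~\eqref{eqn::plane}.
\end{proof}

\end{document}
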